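\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Smooth rigidity for generic Anosov systems]{Smooth rigidity for generic Anosov flows and diffeomorphisms in all dimensions}
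\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension, an open and dense set of transitive $C^\infty$ Anosov flows is rigid: any $C^0$ conjugacy from such a flow to any other $C^\infty$ Anosov flow is a $C^\infty$ diffeomorphism. Likewise, for an open and dense set of transitive Anosov diffeomorphisms, the stable and unstable Jacobians at periodic points determine the $C^\infty$ conjugacy class. Both results also hold within the volume preserving class. There are no assumptions on bunching, on the dimensions of the invariant bundles, or on closeness of the two systems. We also obtain weighted marked length spectrum rigidity, with generic weights, for hyperbolic manifolds of dimension at least three.
\end{abstract}

\maketitle

\section{Introduction}

In low dimension the periodic orbits of a hyperbolic system determine its smooth structure. It has been known for more than thirty years that this fails in higher dimension, and positive results have been limited to special classes of systems. The purpose of this paper is to show that the failure is confined to a nowhere dense set.

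\subsection{Definitions}
Manifolds which carry the dynamics are closed and connected. Flows and diffeomorphisms are $C^\infty$, ``smooth'' means $C^\infty$, and spaces of flows, diffeomorphisms and functions have the $C^\infty$ topology.

A flow $X^t\colon M\to M$ with generator $X$ is {\it Anosov} if there is an invariant splitting $TM=E^s\oplus\R X\oplus E^u$ such that $E^s$ is exponentially contracted in the future and $E^u$ in the past. For an {\it Anosov diffeomorphism} the middle summand is absent. We write $W^s,W^u$ for the strong foliations, $W^{0s},W^{0u}$ for the weak ones, and $J^s,J^u$ for the absolute values of the Jacobians along $E^s,E^u$. An {\it orbit equivalence} is a homeomorphism $H$ which takes oriented orbits of $X_1^t$ to oriented orbits of $X_2^t$. It is a {\it conjugacy} if $H\circ X_1^t=X_2^t\circ H$ for all $t$.

\subsection{Obstructions to smooth conjugacy}
By the Livshits theorem, an orbit equivalence of transitive Anosov flows can be adjusted to a conjugacy exactly when corresponding periodic orbits have equal periods. A differentiable conjugacy must also preserve the eigenvalues at periodic orbits. The basic problem of smooth rigidity is to decide which of these periodic invariants force the conjugacy to be smooth.

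In general none of them do. De la Llave~\cite{dlL} found Anosov diffeomorphisms of $\mathbb T^4$ with the same eigenvalues at all corresponding periodic points whose conjugacy is not Lipschitz. Constant roof suspensions give examples among flows, and there are others. For instance, add to the geodesic vector field of a hyperbolic 3-manifold a small divergence free field tangent to $W^u$. The new flow permutes the leaves of $W^u$ as the old one does, so the periods are unchanged, while the eigenvalues can change.

\subsection{Smooth rigidity: prior results}
For diffeomorphisms of $\mathbb T^2$ and for conjugate transitive flows in dimension 3, matching of eigenvalues implies smoothness, by work of de la Llave, Marco, Moriy\'on and Pollicott~\cite{MM,dlL,Pol}. Gogolev and Rodriguez Hertz~\cite{GRH1} proved that for 3-dimensional volume preserving flows the periods alone suffice, except for constant roof suspensions. The contact case is due to Feldman and Ornstein~\cite{FO}. Gogolev, Leguil and Rodriguez Hertz~\cite{GLRH} proved that a conjugacy between generic dissipative 3-dimensional flows is smooth or exchanges the two SRB measures. They asked whether the second alternative can be excluded generically~\cite[Section~2.5]{GLRH}.

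In higher dimension the known results need additional structure. For flows they cover contact flows with $C^1$ invariant distributions~\cite{Ham93,GRH4,GRH5} and, with a $C^1$ conclusion, generic volume preserving flows of codimension one~\cite{GRH3}. For diffeomorphisms they mostly concern toral automorphisms and perturbations of particular automorphisms; see~\cite{GRH2,KS,W,MP} and the references there. The closest work is that of Gogolev and Leguil~\cite{GL}. They consider a generic diffeomorphism of $\mathbb T^4$ near a de la Llave example and prove that every sufficiently close diffeomorphism with the same periodic eigenvalues is $C^{1+\textup{H\"older}}$ conjugate to it. They ask for a global version, a volume preserving version, and a version which uses only Jacobians~\cite[(Q1)--(Q3)]{GL}.

\subsection{Smooth rigidity: new results}

\begin{theorem}\label{thm_flows}
Let $\cA$ be the space of all transitive Anosov flows on a manifold $M$, or the space of Anosov flows which preserve a given smooth volume. There is an open and dense set $\cU\subset\cA$ with the following property. If $X_1^t\in\cU$ and $H$ is a conjugacy from $X_1^t$ to any Anosov flow $X_2^t$, then $H$ is a $C^\infty$ diffeomorphism.
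\end{theorem}

\begin{theorem}\label{thm_diffeos}
Let $\cA$ be the space of all transitive Anosov diffeomorphisms of $M$, or the space of those which preserve a given smooth volume, or a given symplectic form. There is an open and dense set $\cU\subset\cA$ with the following property. Let $F_1\in\cU$, let $h$ be a conjugacy from $F_1$ to any Anosov diffeomorphism $F_2$, and assume that
$$
J^sF_1^n(p)=J^sF_2^n(h(p)),\qquad J^uF_1^n(p)=J^uF_2^n(h(p))
$$
whenever $F_1^n(p)=p$. Then $h$ is a $C^\infty$ diffeomorphism. For the first of the three spaces it is enough to assume that $|\det DF_1^n(p)|=|\det DF_2^n(h(p))|$.
\end{theorem}

In both theorems the second system is arbitrary. It need not be generic, conservative or close to the first one, and its manifold is not assumed to be diffeomorphic to $M$.

Theorem~\ref{thm_flows} answers the question of~\cite{GLRH} for $C^\infty$ flows, and does so in every dimension. Theorem~\ref{thm_diffeos} extends the de la Llave--Marco--Moriy\'on theorem to generic Anosov diffeomorphisms of any dimension. It gives the three versions asked for in~\cite{GL}, except that our set $\cU$ is $C^\infty$ open rather than $C^2$ open.

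\subsection{Weighted rigidity and the Khalil--Lafont question}
Functions $\phi_1$ and $\phi_2$ {\it match} under an orbit equivalence $H$ if
$$
\int_\beta\phi_1\,dt=\int_{H(\beta)}\phi_2\,dt
$$
for every periodic orbit $\beta$ of $X_1^t$. For diffeomorphisms the integrals are replaced by sums. In the next theorem there is no genericity assumption on the dynamics.

\begin{theorem}\label{thm_weights}
For every transitive Anosov flow $X_1^t$ on $M$ there is a residual set of functions $\phi_1\in C^\infty(M)$ with the following property. If $H$ is an orbit equivalence to an Anosov flow $X_2^t$ under which $\phi_1$ matches some smooth function $\phi_2$, then $H$ can be adjusted along the orbits to a $C^\infty$ diffeomorphism. The same holds for transitive Anosov diffeomorphisms, with the conclusion that the conjugacy is a $C^\infty$ diffeomorphism.
\end{theorem}

Khalil and Lafont asked whether matching of weights along closed geodesics forces two negatively curved metrics to be homothetic. This was settled for surfaces in~\cite{GRH1}, where the higher dimensional problem was raised. We solve it for hyperbolic manifolds and generic weights.

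\begin{corollary}\label{cor_KL}
Let $(S,g_1)$ be a closed real hyperbolic manifold of dimension at least $3$. For a residual set of $\phi_1\in C^\infty(T^1S)$ the following holds. Let $g_2$ be a negatively curved metric on $S$ and $\phi_2$ a smooth function on its unit tangent bundle. If $\phi_1$ and $\phi_2$ have equal integrals over freely homotopic closed geodesics of $g_1$ and $g_2$, then $g_2$ is isometric to $c^2g_1$ for some $c>0$.
\end{corollary}

\subsection{Remarks}
\begin{enumerate}
\item We take from~\cite{GRH1,GLRH,GL} the idea of studying orbits which spend a long time near one periodic orbit. The jets introduced in Section~\ref{sec_jets} are higher order versions of the templates of Tsujii and Zhang~\cite{TZ} and of~\cite{GLRH}. Looking for functions which are smooth for both systems is the idea of the matching functions technique~\cite{GRH2,GRH3}.
\item There are two new ingredients. First, we do not extract leading terms from period expansions. Instead we extend the matching relation to the Zariski closure of the set of jets, where it can be differentiated although the invariant foliations are only H\"older. This gives smoothness on a piece of one unstable leaf. Second, we prove that smoothness on a piece of one leaf always implies uniform smoothness on all leaves (Theorem~\ref{thm_spread}).
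\item The proofs use many derivatives, and we make no claim in finite regularity. We do not classify the exceptional systems. In particular, Theorem~\ref{thm_flows} says nothing about ordinary marked length spectrum rigidity.
\end{enumerate}

\section{Preliminaries}

We use freely the standard theory of hyperbolic sets~\cite{KH}. In particular, local invariant manifolds are smooth and depend continuously, in the $C^\infty$ topology, on the point and on the system. For a transitive Anosov flow all weak leaves are dense. An orbit equivalence can be made H\"older by moving it along the orbits~\cite[Section~19.1]{KH}. A diffeomorphism is treated as its suspension flow with roof $1$.

\subsection{Weights}
Let $d=\dim E^u$ and $d_s=\dim E^s$. Let $\hat M$ be the bundle of $d$-planes in $TM/\R X$, and let $E\colon M\to\hat M$ be the section given by $E^u$. The flow lifts to $\hat M$ and contracts the fibers near $E(M)$, so $E(M)$ is a hyperbolic set of the lifted flow.

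A {\it $u$-weight} is a function $\phi=\Phi\circ E$, where $\Phi\in C^\infty(\hat M)$ is regarded as part of the data. Smooth functions on $M$ are $u$-weights, and so is the infinitesimal unstable Jacobian. An {\it $s$-weight} is a $u$-weight of the reversed flow. For a diffeomorphism $F$, a smooth function of a $d$-plane, such as the logarithm of the Jacobian of $F$ on that plane, gives a $u$-weight of the suspension after multiplication by a bump function of time.

Fix a $u$-weight $\phi$. If $z=X^\tau(w)$ with $\tau$ small and $w\in W^u_{loc}(q)$, respectively $w\in W^s_{loc}(q)$, set
\begin{align*}
a(q,z)&=\int_0^\tau\phi(X^tw)\,dt+\int_{-\infty}^0\big(\phi(X^tw)-\phi(X^tq)\big)\,dt,\\
b(q,z)&=-\int_0^\tau\phi(X^tw)\,dt+\int_0^{\infty}\big(\phi(X^tw)-\phi(X^tq)\big)\,dt.
\end{align*}
Thus $a$ compares the integrals of $\phi$ over the pasts of $z$ and $q$, and $b$ compares those over their futures. The same formulas, written for $\Phi$ and the lifted flow, define smooth functions on the local weak unstable and weak stable manifolds of $E(q)$ in $\hat M$. They depend continuously, in the $C^\infty$ topology, on $q$, $X$ and $\Phi$. Since $E$ is smooth along weak unstable leaves, $a(q,\cdot)$ is smooth already on $W^{0u}_{loc}(q)$.

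\subsection{The local picture at a periodic orbit}\label{sec_local}
Let $p$ be a periodic point, $\Sigma$ a small transversal through $p$, and $f$ the return map. Let $W^s_\Sigma(z)$ and $W^u_\Sigma(z)$ be the traces on $\Sigma$ of the local weak leaves of $z$. We choose coordinates $(\xi,\eta)\in\R^{d_s}\times\R^d$ in which
$$
W^s_\Sigma(p)=\{\eta=0\},\qquad W^u_\Sigma(p)=\{\xi=0\}.
$$
The letters $x$ and $y$ will denote points of $W^s_\Sigma(p)$ and $W^u_\Sigma(p)$, respectively.

Let $r(z)$ be the integral of $\phi$ from $z$ to $f(z)$. Then $r(z)=\hat r(z,T_zW^u_\Sigma(z))$, where $\hat r$ is a smooth function of a point and a $d$-plane. On unstable and stable leaves, respectively, we have
\begin{equation}\label{eq_ab}
a(fq,fz)=a(q,z)+r(z)-r(q),\qquad b(q,z)=b(fq,fz)+r(z)-r(q).
\end{equation}

Now let $H$ be a H\"older orbit equivalence of transitive Anosov flows under which two $u$-weights match. We mark the objects of the second flow by a prime. Sliding along orbits, $H$ induces a local homeomorphism $h\colon\Sigma\to\Sigma'$. It conjugates $f$ to $f'$ and preserves both foliations, so $d'=d$ and $d_s'=d_s$. By the Livshits theorem, the difference of the integrals of the weights over corresponding orbit segments is a coboundary. Hence there is a continuous function $u$ on $\Sigma$ such that
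\begin{equation}\label{eq_livshits}
\begin{gathered}
r-r'\circ h=u\circ f-u,\\
a(q,z)-a'(hq,hz)=u(z)-u(q),\qquad b(q,z)-b'(hq,hz)=u(q)-u(z).
\end{gathered}
\end{equation}

\subsection{Jets and free periodic points}\label{sec_jets}
Write $W^u_\Sigma(x)$ as the graph $\xi=g_x(\eta)$ and put $a_x(\eta)=a(x,(g_x(\eta),\eta))$. Let $\cJ^k$ be the vector space of pairs $(g,a)$, where $g\colon\R^d\to\R^{d_s}$ is a polynomial of degree at most $k+1$, and $a\colon\R^d\to\R$ is a polynomial of degree at most $k$ with $a(0)=0$. Let $\cV^k\subset\cJ^k$ be the subspace $g=0$. Denote by $j(x)\in\cJ^k$ the pair of Taylor polynomials of $(g_x,a_x)$ at $\eta=0$. The map $j$ is continuous, but usually not smooth.

\begin{definition}
The pair $(X^t,\phi)$ is {\it $k$-free at $p$} if the following holds for all $x$ sufficiently close to $p$. Whenever a smooth function $\Theta$, defined near $j(x)$, vanishes at $j(\tilde x)$ for all $\tilde x$ near $x$, its differential at $j(x)$ vanishes on $\cV^k$.
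\end{definition}

In other words, no Taylor coefficient of $a_x$ of order $1,\dots,k$ is locally a smooth function of the other coordinates of $j(x)$. A change of transversal or of coordinates acts on $\cJ^k$ by a local diffeomorphism which permutes the cosets of $\cV^k$. So the definition does not depend on these choices.

Let $\Lambda_0$ be the spectral radius of $Df(p)$. Let $\lambda_0<1$ be the largest modulus among the stable eigenvalues and the inverses of the unstable eigenvalues. Put $\ell=d_s(d+1)$. We call $k$ {\it admissible} if
\begin{equation}\label{eq_adm}
\lambda_0^{k+1}\Lambda_0^{\ell+1}<1.
\end{equation}
All large $k$ are admissible, and~\eqref{eq_adm} is an open condition on the flow. Since $\lambda_0\Lambda_0\ge1$, it implies $k\ge \ell+1$. We say that a $u$-weight is {\it free} if it is $k$-free at some periodic point for some admissible $k$. An $s$-weight is free if it is free for the reversed flow.

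The return map sends a disc $\Delta$ with a function $a$ on it to the disc $f(\Delta)$ with the function $(a+\hat r(\cdot,T\Delta))\circ f^{-1}$, taken up to a constant. This {\it graph transform} induces a local diffeomorphism $\cF$ of $\cJ^k$, and $\cF(j(x))=j(fx)$ by~\eqref{eq_ab}. Write $Df(p)=A_s\oplus A_u$. The differential of $\cF$ at its fixed point $j(p)$ is block triangular. Its diagonal blocks are $g\mapsto A_s\circ g\circ A_u^{-1}$ and $a\mapsto a\circ A_u^{-1}$, acting on homogeneous polynomials. Hence its eigenvalues are non-zero, have modulus at most $\lambda_0$, and do not depend on the weight.

\subsection{Normal forms and Zariski closures}
By Sternberg's theorem~\cite{St} (see also~\cite{GK}), a germ of a smooth diffeomorphism at a fixed point, with all eigenvalues inside the unit circle, is smoothly conjugate to a polynomial diffeomorphism $P$ whose iterates $P^n$, $n\in\mathbb Z$, have uniformly bounded degrees. We call the corresponding coordinates {\it normal}. The components of the maps $P^n$ span a finite dimensional space on which composition with $P$ acts linearly and invertibly. So the coefficients of $P^n$ grow at most exponentially in $|n|$.

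\begin{lemma}\label{lemma_poly}
Let $P$ and $Q$ be contractions in normal coordinates. A smooth germ $\pi$ with $\pi(0)=0$ and $\pi\circ P=Q\circ\pi$ is a polynomial.
\end{lemma}

\begin{proof}
We have $\pi=Q^{-n}\circ\pi\circ P^n$. Let $\pi_l$ be the Taylor polynomial of $\pi$ of degree $l$. Then $\pi\circ P^n-\pi_l\circ P^n=O(\lambda^{ln})$, with $\lambda<1$ independent of $l$. So for large $l$ the polynomials $Q^{-n}\circ\pi_l\circ P^n$, whose degrees are bounded in $n$, converge to $\pi$ uniformly near $0$.
\end{proof}

\begin{lemma}\label{lemma_zariski}
Let $U$ be a non-empty open subset of a Euclidean space, let $\bs\colon U\to\R^N$ be continuous, and let $\pi_1,\dots,\pi_m$ be polynomial maps on $\R^N$. There are a non-empty open set $U'\subset U$ and a submanifold $\cX\supset\bs(U')$, contained in the Zariski closure of $\bs(U)$, on which each $\pi_i$ has constant rank.
\end{lemma}

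\begin{proof}
By the Noetherian property, choose a non-empty open $U_0\subset U$ for which the Zariski closure $Z$ of $\bs(U_0)$ is minimal. Every non-empty open subset of $U_0$ then has Zariski dense image in $Z$. Hence the preimage of any non-empty Zariski open subset of $Z$ is open and dense in $U_0$.

The points of $Z$ where the differentials of the polynomials vanishing on $Z$ have maximal rank form a non-empty Zariski open set. It is a submanifold whose tangent spaces are the common kernels of these differentials~\cite{Wh}. Inside it, the points where $\pi_i|_Z$ has maximal rank form a non-empty Zariski open set. Let $\cX$ be the intersection of these $m$ sets, and let $U'$ be its preimage in $U_0$.
\end{proof}

\subsection{Smoothness along unstable leaves}\label{sec_charts}
Cover $M$ by finitely many small flow boxes. Equip each of them with a submersion $\pi$ to $\R^d$ which is constant along the orbits and restricts to uniformly smooth coordinates on the local unstable leaves. We say that $\pi$ is a {\it chart at $q$} if its domain contains the ball about $q$ of a fixed radius, much smaller than the Lebesgue number of the cover. Given an orbit equivalence $H$ and charts $\pi$ at $q$ and $\pi'$ at $H(q)$, define
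$$
h_q(\pi(z))=\pi'(H(z)),\qquad z\in W^{0u}_{loc}(q).
$$
This map is defined on a ball of uniform radius about $\pi(q)$. We say that $H$ is {\it uniformly smooth along unstable leaves} if the maps $h_q$ are bounded in $C^l$ for every $l$. Moving $H$ along the orbits composes the $h_q$ with uniformly smooth holonomies, and so does not affect this property.

\section{Proof of Theorems~\ref{thm_flows} and~\ref{thm_diffeos}}

We derive the theorems from three statements, which are proved in the next three sections. In the first two, $H$ is an orbit equivalence between transitive Anosov flows $X_1^t$ and $X_2^t$.

\begin{theorem}\label{thm_leaf}
Assume that $u$-weights $\phi_1$ and $\phi_2$ match under $H$, and that $(X_1^t,\phi_1)$ is $k$-free at $p$ for an admissible $k$. Then $h$ restricts to a smooth diffeomorphism from a non-empty open subset of $W^u_\Sigma(p)$ to an open subset of $W^u_{\Sigma'}(h(p))$.
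\end{theorem}

\begin{theorem}\label{thm_spread}
If, for one point $q$, the map $h_q$ is smooth in a neighborhood of $\pi(q)$, then $H$ is uniformly smooth along unstable leaves.
\end{theorem}

\begin{proposition}\label{prop_generic}
In each of the following cases the weight is free for all systems in an open and dense subset of $\cA$:
\begin{enumerate}
\item $\cA$ is as in Theorem~\ref{thm_flows} and the weight is $1$;
\item $\cA$ is as in Theorem~\ref{thm_diffeos} and the weight is $\log J^uF$;
\item $\cA$ consists of all transitive Anosov diffeomorphisms and the weight is $\log|\det DF|$.
\end{enumerate}
\end{proposition}

The first two statements combine into a criterion for smoothness.

\begin{proposition}\label{prop_criterion}
Assume that under $H$ a free $u$-weight of $X_1^t$ matches a $u$-weight of $X_2^t$, and a free $s$-weight of $X_1^t$ matches an $s$-weight of $X_2^t$. Then $H$ can be adjusted along the orbits to a smooth diffeomorphism. If $H$ is a conjugacy, then $H$ itself is a smooth diffeomorphism.
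\end{proposition}

\begin{proof}
By Theorem~\ref{thm_leaf}, both $H$ and $H^{-1}$ satisfy the assumption of Theorem~\ref{thm_spread}. So both are uniformly smooth along unstable leaves and, by reversing time, along stable leaves. Journ\'e's lemma~\cite{J} says that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth.

If $H$ is a conjugacy, then it preserves the strong foliations and $h_q$ is the coordinate expression of $H|_{W^u_{loc}(q)}$. Hence $H$ is uniformly smooth along $W^{0u}$, and similarly along $W^s$. By Journ\'e's lemma $H$ is smooth, and the same applies to $H^{-1}$.

In general, Journ\'e's lemma shows that $H$ induces smooth diffeomorphisms between local transversals. So on the sets of a finite open cover there are continuous functions $u_i$ such that $q\mapsto X_2^{u_i(q)}H(q)$ is smooth. The differences $u_i-u_j$ are smooth. Combining the $u_i$ by a partition of unity we get a smooth map $\bar H=X_2^{\bar u}H$. It satisfies $\bar H(X_1^tq)=X_2^{\tau(q,t)}\bar H(q)$ for a smooth cocycle $\tau$, and $\tau(\cdot,T)>0$ for large $T$. Finally move $\bar H(q)$ by the time $\frac1T\int_0^T\tau(q,t)\,dt$. The resulting map has derivative $\tau(q,T)/T>0$ along the orbits, and is the required diffeomorphism.
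\end{proof}

To prove Theorems~\ref{thm_flows} and~\ref{thm_diffeos}, let $\cU$ be the intersection of the set given by Proposition~\ref{prop_generic} with its image under time reversal. It is open and dense. A conjugacy of flows matches the weights $1$ and $1$. The assumptions of Theorem~\ref{thm_diffeos} say that the weights of case (2), respectively (3), match both for $F_1,F_2$ and for their inverses. So Proposition~\ref{prop_criterion} applies in all cases. \qed

\section{Proof of Theorem~\ref{thm_leaf}}

We may assume that $H$ is H\"older. The constructions of the first two subsections are made for both flows.

\subsection{Normalization}
We lift $f$ to the bundle of $d$-planes in $T\Sigma$, near $E(p)$, and adjoin the slope of the plane to the coordinate $\xi$. From now on $\xi\in\R^\ell$, the letter $f$ denotes the lifted map, and $r$ denotes the smooth function $\hat r$. The two axes are still the invariant manifolds of a hyperbolic fixed point. The new eigenvalues are quotients of stable by unstable ones, so $\lambda_0$ and $\Lambda_0$ do not change.

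The leaf $W^u_\Sigma(x)$ lifts to the graph of $(g_x,Dg_x)$, which we again denote by $g_x$. It carries the function $a_x$. The planes over $W^s_\Sigma(y)$ form a graph $\eta=\gamma_y(\xi)$. It carries the smooth function $b_y(\xi)$ given by the lifted version of $b(y,\cdot)$, and $b_y(0)=0$. Let
$$
v(\xi,\eta)=\sum_{i\ge1}\big(r(f^{-i}(0,\eta))-r(0)\big)-\sum_{i\ge0}\big(r(f^i(\xi,0))-r(0)\big).
$$
This function is smooth. We replace $r$, $a(q,z)$ and $b(q,z)$ by
$$
r-r(0)-v\circ f+v,\qquad a(q,z)-v(z)+v(q),\qquad b(q,z)+v(z)-v(q).
$$
Relations~\eqref{eq_ab} persist. Since $r(0)=r'(0)$, so do relations~\eqref{eq_livshits}, with a new function $u$. Now $r$ vanishes on both axes, so $a_p=0$ and $b_p=0$. The pairs
$$
s_x=(g_x,a_x),\qquad t_y=(\gamma_y,b_y)
$$
therefore tend to $0$ in $C^\infty$ as $x,y\to p$. Also, by~\eqref{eq_livshits}, $u$ is $f$-invariant on $W^s_\Sigma(p)\cup W^u_\Sigma(p)$, hence constant there.

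\subsection{The action of a long orbit segment}
Fix $\lambda\in(\lambda_0,1)$ and $\Lambda>\Lambda_0$. For the first flow we require that
\begin{equation}\label{eq_adm2}
\lambda^{k+1}\Lambda^{\ell+1}<1.
\end{equation}
Choose adapted norms and a small product of balls $B=B^\ell\times B^d$ on which $f$ is $C^1$ close to its linear part and is $\Lambda$-Lipschitz.

We use Shilnikov's boundary value problem~\cite{Sh}. For each $(\xi,\eta)\in B$ there is a unique orbit $z_0,\dots,z_n$ in $B$ such that $z_0$ has first coordinate $\xi$ and $z_n$ has second coordinate $\eta$. Let $Y_n(\xi,\eta)$ be the second coordinate of $z_0$, let $\Xi_n(\xi,\eta)$ be the first coordinate of $z_n$, and let $R_n(\xi,\eta)=\sum_{i<n}r(z_i)$. For every $l$,
\begin{equation}\label{eq_shil}
\|\Xi_n\|_{C^l}+\|Y_n\|_{C^l}+\|R_n\|_{C^l}\le C_l\lambda^n.
\end{equation}
Indeed, the orbit is the fixed point of a map which is a contraction in the supremum norm and whose derivatives of each order are bounded independently of $n$. So the derivatives of the $z_i$ in $(\xi,\eta)$ are bounded independently of $i$ and $n$. By invariance of the axes, the two coordinates of $z_i$ are $O(\lambda_1^i)$ and $O(\lambda_1^{n-i})$ for some $\lambda_1<\lambda$. Also $|r(\xi,\eta)|\le C|\xi||\eta|$. Thus the three functions are $O(n\lambda_1^n)$ in $C^0$ and $O(n)$ in every $C^l$, and interpolation gives~\eqref{eq_shil}.

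Let $K\ge k$ be an integer, to be chosen later. Consider pairs $s=(g,a)$ of functions on $B^d$ and pairs $t=(\gamma,b)$ of functions on $B^\ell$. We assume that they are small in $C^{K+1}$ and that $a(0)=b(0)=0$. For large $n$, by~\eqref{eq_shil} and the contraction principle, the equations
\begin{equation}\label{eq_bvp}
\eta=Y_n(g(\eta),\gamma(\xi)),\qquad \xi=\Xi_n(g(\eta),\gamma(\xi))
\end{equation}
have a unique solution $\eta_n(s,t)$, $\xi_n(s,t)$. It describes the orbit which goes from the graph of $g$ to the graph of $\gamma$ in $n$ steps. The second coordinate of the last point of this orbit is $y_n(s,t)=\gamma(\xi_n)$. We define the {\it action}
$$
A_n(s,t)=a(\eta_n)+R_n(g(\eta_n),\gamma(\xi_n))+b(\xi_n).
$$
Since $\eta_n$ and $\xi_n$ are $O(\lambda^n)$, replacing $s$ and $t$ by their Taylor polynomials of degree $K$ changes $A_n$ by $O(\lambda^{Kn})$.

Let $\cS^K$ and $\cT^K$ be the spaces of pairs $s$ and $t$ which are polynomials of degree at most $K$. We always work in small fixed neighborhoods of $0$ in these spaces. As in Section~\ref{sec_jets}, the forward and backward graph transforms induce local diffeomorphisms $\cF$ of $\cS^K$ and $\cG$ of $\cT^K$. They fix $0$, and their eigenvalues there have modulus at most $\lambda_0$. Put $y(t)=\gamma(0)$.

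\begin{lemma}\label{lemma_action}
On $\cS^K\times\cT^K$ the following hold for large $n$.
\begin{enumerate}
\item The functions $A_n$ are bounded in every $C^l$ uniformly in $n$, and $y_n\to y$ in $C^1$.
\item For fixed $s$, the value $y_n$ determines $\eta_n$, and
$$|y_n(s,t)-y_n(s,\tilde t)|\le C\Lambda^n|\eta_n(s,t)-\eta_n(s,\tilde t)|.$$
\item There are uniformly bounded vectors $\zeta_n(s,t)\in\R^\ell$ such that the derivative of $A_n$ in any direction $(\dot g,\dot a)\in\cS^K$ equals $\dot a(\eta_n)+\zeta_n\cdot\dot g(\eta_n)$.
\item In normal coordinates for $\cF$ and $\cG$ we have $A_n=P_n+O(\lambda^{Kn/3})$, where the $P_n$ are polynomials whose degrees are bounded in $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq_shil} and the implicit function theorem, $\eta_n$ and $\xi_n$ are $O(\lambda^n)$ in every $C^l$ as functions of $(s,t)$. This gives (1).

The point $\eta_n$ is the unique solution of $\eta=Y_n(g(\eta),y_n)$. Also, $y_n$ is the second coordinate of $f^n(g(\eta_n),\eta_n)$, and the orbits stay in $B$. This gives (2).

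Differentiating~\eqref{eq_bvp} in the direction $(\dot g,\dot a)$ we get
$$
(I+O(\lambda^n))(\dot\eta_n,\dot\xi_n)=\partial_\xi(Y_n,\Xi_n)\,\dot g(\eta_n),
$$
where the matrices do not depend on the direction. So $\dot\eta_n$ and $\dot\xi_n$ are bounded linear functions of $\dot g(\eta_n)$. Substituting them in the derivative of $A_n$ gives (3).

For (4) let $m=\lfloor n/3\rfloor$. The $m$-th graph transform of $s$ is the pair
$$
\tilde\eta\mapsto\big(\Xi_m(g(\eta),\tilde\eta),\ a(\eta)+R_m(g(\eta),\tilde\eta)\big),\quad\text{where }\eta=Y_m(g(\eta),\tilde\eta).
$$
It is small in $C^{K+1}$ by~\eqref{eq_shil}, and its $K$-jet is $\cF^m(s)$. The same holds for the $m$-th backward transform of $t$. The action $A_n(s,t)$ is equal to the action $A_{n-2m}$ of these two transforms. Therefore
$$
A_n(s,t)=A_{n-2m}(\cF^ms,\cG^mt)+O(\lambda^{Kn/3}).
$$
The arguments on the right are $O(\lambda^m)$. So, by (1), we may replace $A_{n-2m}$ by its Taylor polynomial of degree $K$ in normal coordinates at the cost of an error of the same order. It remains to recall that $\cF^m$ and $\cG^m$ have bounded degree in these coordinates.
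\end{proof}

\subsection{Differentiating the matching relation}
For $x$ and $y$ close to $p$, the action $A_n(s_x,t_y)$ is computed along the lift by $E$ of the orbit from $W^u_\Sigma(x)$ to $W^s_\Sigma(y)$. The map $h$ takes this orbit to the corresponding orbit of $f'$. Summing~\eqref{eq_livshits} along it we get
\begin{equation}\label{eq_match}
A_n(s_x,t_y)-A'_n(s'_{hx},t'_{hy})=u(y)-u(x)=0.
\end{equation}

Let $\mu=\max(\lambda,\lambda')$, and choose $K\ge k$ with $\mu^{K/6}\le\lambda^{k+1}$. For $\bs=(s,s')$ and $\bt=(t,t')$ put
$$
\Delta_n(\bs,\bt)=A_n(s,t)-A_n'(s',t').
$$
Let $\bs(x)$ be the pair of $K$-jets of $s_x$ and $s'_{hx}$, and define $\bt(y)$ in the same way. These are continuous maps on small neighborhoods of $p$ in $W^s_\Sigma(p)$ and $W^u_\Sigma(p)$. Let $Z^s$ and $Z^u$ be the Zariski closures of their images, taken in the normal coordinates of the four jet spaces.

By~\eqref{eq_match} and Lemma~\ref{lemma_action}(4), the polynomials $P_n-P_n'$ are $O(\mu^{Kn/3})$ on the set of all points $(\bs(x),\bt(y))$. Consider the finite dimensional space of polynomials of the relevant degree, modulo those which vanish on this set. The supremum over the set is a norm on this space, and the supremum over a bounded part of $Z^s\times Z^u$ is a seminorm. Hence, in our fixed neighborhood of $0$,
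\begin{equation}\label{eq_closure}
\Delta_n=O(\mu^{Kn/3})\quad\text{on }Z^s\times Z^u.
\end{equation}

Let $\pi(\bs)\in\cS^k$ be the $k$-jet of the first component $s$. By Lemma~\ref{lemma_poly}, $\pi$ is polynomial in normal coordinates. Lemma~\ref{lemma_zariski} gives a point $x_0$, as close to $p$ as we wish, and a submanifold $\cX\subset Z^s$ which contains $\bs(x)$ for all $x$ near $x_0$ and on which $\pi$ has constant rank. Put $\bs_0=\bs(x_0)$. After shrinking $\cX$ around $\bs_0$, its image $\pi(\cX)$ is a submanifold and $\pi\colon\cX\to\pi(\cX)$ is a submersion.

We have $\pi(\bs(x))=\iota(j(x))$, where $\iota\colon\cJ^k\to\cS^k$ is the smooth map, defined near $j(p)$, which lifts the disc and corrects the function by $v$. This map commutes with translations by $\cV^k$. If $\Theta$ vanishes on $\pi(\cX)$, then $k$-freeness applied to $\Theta\circ\iota$ shows that $d\Theta$ vanishes on $\cV^k$ at $\pi(\bs_0)$. So $\cV^k$ is tangent to $\pi(\cX)$ at this point.

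Consequently, to every polynomial $Q$ on $\R^d$ of degree at most $k$ with $Q(0)=0$ we can assign, linearly in $Q$, a vector
$$
\sigma_Q=\big((\dot g_Q,\dot a_Q),(\dot g'_Q,\dot a'_Q)\big)\in T_{\bs_0}\cX
$$
such that $\dot g_Q$ and $\dot a_Q-Q$ have zero $k$-jets at $0$.

Restrict $\Delta_n(\cdot,\bt)$ to $\cX$. It satisfies~\eqref{eq_closure} and has bounded second derivatives, so its differential at $\bs_0$ is $O(\mu^{Kn/6})$. We evaluate this differential on $\sigma_Q$ by Lemma~\ref{lemma_action}(3), and use $\eta_n=O(\lambda^n)$. The result is
\begin{equation}\label{eq_key}
Q(\eta_n)=\dot a'_Q(\eta'_n)+\zeta'_n\cdot\dot g'_Q(\eta'_n)+O\big(\|Q\|\lambda^{(k+1)n}\big),
\end{equation}
uniformly for $\bt\in Z^u$ near $0$. Here and below $\eta_n,\eta_n',\zeta_n',y_n,y_n'$ are evaluated at $(\bs_0,\bt)$.

\subsection{End of the proof}
Relation~\eqref{eq_key} says that, once $\eta_n'$ is fixed, all polynomials in $\eta_n$ of degree at most $k$ are almost affine functions of the $\ell$ components of $\zeta_n'$. We now show that this leaves no room for $y$ to vary when $y'$ is fixed.

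The maps $y$ and $y'$ intertwine $\cG$ and $\cG'$ with the inverse return maps on the unstable axes. By Lemma~\ref{lemma_poly} they are polynomial in normal coordinates. Lemma~\ref{lemma_zariski} gives a non-empty open set $U\subset W^u_\Sigma(p)$ and a submanifold $\cY\subset Z^u$, containing $\bt(U)$, on which $y$, $y'$ and $(y,y')$ have constant rank. The images of $y$ and $y'$ contain the open sets $U$ and $h(U)$. So both maps are submersions on $\cY$.

Suppose that $(y,y')$ has rank $d$. Then a small neighborhood in $\cY$ of a point of $\bt(U)$ is mapped onto a $d$-dimensional submanifold which projects diffeomorphically to both factors. This submanifold contains the graph of $h$ over an open set, and the theorem follows.

Suppose now that the rank is greater than $d$. Then $y$ has positive rank on the fibers of $y'$. So there are points $\bt_1,\dots,\bt_{\ell+2}\in\cY$ with a common value $y'_*$ of $y'$ and with pairwise distinct values of $y$. Since $y_n'\to y'$ in $C^1$ and $y'$ is a submersion, there are points $\bt_{i,n}\to\bt_i$ in $\cY$ at which $y_n'=y'_*$.

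Denote by $\eta^{(i)}$ and $\zeta^{(i)}$ the values of $\eta_n$ and $\zeta_n'$ at $\bt_{i,n}$. By Lemma~\ref{lemma_action}(2), $\eta'_n$ takes the same value at all $\ell+2$ points. The values of $y_n$ converge to the distinct points $y(\bt_i)$, so the same lemma gives
$$
|\eta^{(i)}-\eta^{(j)}|\ge c\Lambda^{-n}\qquad(i\ne j).
$$
Choose numbers $c_1,\dots,c_{\ell+2}$, depending on $n$, such that
$$
\sum c_i=0,\qquad\sum c_i\zeta^{(i)}=0,\qquad\max|c_i|=|c_{i_0}|=1.
$$
This is possible because there are only $\ell+1$ linear conditions. In the corresponding linear combination of the relations~\eqref{eq_key} the primed terms cancel, and we get
$$
\sum_ic_iQ(\eta^{(i)})=O\big(\|Q\|\lambda^{(k+1)n}\big).
$$
As $\sum c_i=0$, this holds for all $Q$ of degree at most $k$, whatever their constant term. Take
$$
Q(\eta)=\prod_{i\ne i_0}\Big\langle\eta-\eta^{(i)},\frac{\eta^{(i_0)}-\eta^{(i)}}{|\eta^{(i_0)}-\eta^{(i)}|}\Big\rangle .
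$$
Its degree is $\ell+1\le k$, its norm is bounded, and it vanishes at $\eta^{(i)}$ for $i\ne i_0$. We obtain
$$
(c\Lambda^{-n})^{\ell+1}\le|Q(\eta^{(i_0)})|\le C\lambda^{(k+1)n}
$$
for all large $n$. This contradicts~\eqref{eq_adm2}. \qed

\section{Proof of Theorem~\ref{thm_spread}}

Transporting a smooth piece of $H$ by the dynamics gives exponentially large bounds on its derivatives, so one cannot simply pass to the limit. What survives is approximation by polynomials of bounded degree.

\begin{lemma}\label{lemma_comp}
Consider a family of maps from a ball about $0\in\R^d$ to $\R^d$ which fix $0$ and are bounded in every $C^l$. For each $\eps\in(0,1)$ there are $D$ and $N_0$ with the following property. For any maps $\psi_1,\dots,\psi_N$ of the family, $N\ge N_0$, there is a polynomial map $P$ of degree at most $D$ such that
$$
|\psi_N\circ\dots\circ\psi_1(z)-P(z)|\le e^{-N}
$$
for every $z$ whose trajectory $z,\psi_1(z),\psi_2\psi_1(z),\dots$ stays in the ball of radius $e^{-\eps N}$.
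\end{lemma}

\begin{proof}
Let $L\ge2$ be a common Lipschitz constant. Divide the composition into blocks of length at most $m=\lfloor\eps N/(4\log L)\rfloor$. We can do this with at most $m_0=8\eps^{-1}\log L+1$ blocks.

Each block is defined on a ball of radius $cL^{-m}>2e^{-\eps N}$. By the chain rule and induction, its $l$-th derivative is bounded by $C_lL^{lm}\le C_le^{l\eps N/4}$. So on the ball of radius $2e^{-\eps N}$ it differs from its Taylor polynomial of degree $l-1$ by $O(e^{-3l\eps N/4})$.

Let $P$ be the composition of these Taylor polynomials. Its degree is at most $l^{m_0}$. Fix $l$ with $3l\eps/4>\log L+2$. By induction on the blocks, the approximate trajectory stays within
$$
Cm_0L^Ne^{-3l\eps N/4}\le e^{-N}
$$
of the true one. In particular it never leaves the ball of radius $2e^{-\eps N}$.
\end{proof}

We may assume that $H$ is H\"older. The weak unstable foliation is H\"older too. Hence, for some $\theta\in(0,1)$, the maps $h_w$ are uniformly $\theta$-H\"older and, for nearby points and a common choice of charts,
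\begin{equation}\label{eq_holder}
\|h_w-h_{\tilde w}\|_{C^0}\le C\dist(w,\tilde w)^\theta.
\end{equation}

Let $V\subset W^u(q)$ be a small open disc about $q$ such that $h_q$ is smooth near the closure of $\pi(V)$. All weak stable leaves are dense, so by compactness there is $R$ such that every strong stable ball of radius $R$ meets $V_R=\bigcup_{|t|\le R}X_1^t(V)$. At the points $\tilde q\in V_R$ the maps $h_{\tilde q}$ are smooth on balls of uniform radius, with uniform bounds.

Take any point $w$ and a large integer $n$. Choose $q_0\in V_R\cap W^s_R(X_1^{-n}w)$ and put $q_i=X_1^i(q_0)$. Then $\dist(q_n,w)\le Ce^{-cn}$, with uniform constants $C$ and $c\in(0,1)$. Choose charts at all $q_i$ and $H(q_i)$, using for $i=n$ the charts at $w$ and $H(w)$. Translate them so that these points correspond to $0$, and write $h_i=h_{q_i}$.

Let $G_i$ and $G_i'$ be the coordinate expressions, on weak unstable leaves, of the holonomies along the orbits from $q_i$ to $q_{i+1}$ and from $H(q_i)$ to $H(q_{i+1})$. They and their inverses are uniformly smooth, and $h_{i+1}\circ G_i=G'_i\circ h_i$. Therefore
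$$
h_n=G'_{n-1}\circ\dots\circ G'_0\circ h_0\circ G_0^{-1}\circ\dots\circ G_{n-1}^{-1}.
$$

Let $\eps\in(0,c)$ and $\rho=e^{-\eps n}$. Follow a point of the ball of radius $2\rho$ through this composition of $N=2n+1$ maps. During the first $n$ steps it stays in the ball of radius $C\rho$, since unstable leaves contract in the past. Its later positions are images of the earlier ones under the maps $h_i$, so they lie in the ball of radius $C\rho^\theta$. Hence Lemma~\ref{lemma_comp} applies, with $\theta\eps/3$ in place of $\eps$.

Together with~\eqref{eq_holder}, the lemma shows that on the ball of radius $\rho$ about $\pi(w)$ the map $h_w$ is within $Ce^{-c\theta n}=C\rho^{c\theta/\eps}$ of a polynomial, whose degree is bounded in terms of $\eps$. Here $w$ and $n$ are arbitrary, and $h_w$ does not change when $w$ moves in its local unstable leaf. Since $\eps$ is arbitrary as well, we have proved the following. For each $K$ there are $D$ and $C$ such that, on every ball of small radius $\rho$, each map $h_w$ is within $C\rho^K$ of a polynomial of degree at most $D$.

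This is Campanato's criterion for smoothness~\cite{Ca}. We recall the argument. Let $\chi$ be a smooth function supported in the unit ball such that convolution with $\chi_\rho=\rho^{-d}\chi(\cdot/\rho)$ fixes polynomials of degree at most $D$. Then the $l$-th derivatives of $h_w*(\chi_\rho-\chi_{\rho/2})$ are $O(\rho^{K-l})$. Summing over dyadic $\rho$ gives a uniform bound for $h_w$ in $C^l$ for every $l<K$. \qed

\section{Proof of Proposition~\ref{prop_generic}}\label{sec_generic}

Fix a system in $\cA$, a periodic point $p$ and an admissible $k$. We return to the notation of Section~\ref{sec_jets} and write $\cJ=\cJ^k$. Note that in all three cases $\Phi$ depends continuously on the system. We will give a condition at $p$ which implies $k$-freeness for all nearby systems, and then achieve it by a small perturbation.

\subsection{Jets along nearby stable leaves}\label{sec_nearby}
For $y\in W^u_\Sigma(p)$ let $\cJ_y$ be the space of jets, of the same orders as before, of discs with a function, based at points of $W^s_\Sigma(y)$. For $z\in W^s_\Sigma(y)$ let $j(z)\in\cJ_y$ be the jet of $(W^u_\Sigma(z),a(z,\cdot))$ at $z$. Write $W^s_\Sigma(y)$ as a graph $\eta=\gamma_y(\xi)$. We identify $\cJ_y$ with $\cJ$ using the coordinates $(\xi,\eta-\gamma_y(\xi))$, followed by the translation which takes $j(y)$ to $0$.

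The graph transform gives local diffeomorphisms
$$
\cF_y\colon(\cJ_y,0)\to(\cJ_{fy},0),\qquad\cF_y(j(z))=j(fz).
$$
We choose the coordinates on $\Sigma$ continuously in the system. Then $\cF_y$ depends continuously, in the $C^\infty$ topology, on $y$ and on the system. The jet $j(z)$ is continuous in $z$ and in the system.

In the symplectic case all the leaves are Lagrangian. There we take Darboux coordinates $(\xi,\eta)$; the change of coordinates above is then symplectic. Throughout this section we replace $\cJ$, in that case, by the subspace where $g$ is a gradient. It contains $\cV^k$ and all $j(z)$, and it is invariant under the maps $\cF_y$.

Choose a norm on $\cJ$, a number $\lambda<1$ and an integer $\kappa\ge1$ such that
\begin{equation}\label{eq_kappa}
\|D\cF_y\|\le\lambda,\qquad\|(D\cF_y)^{-1}\|\le\lambda^{-\kappa}
\end{equation}
on a small ball about $0$, for all $y$ close to $p$ and all nearby systems. The condition is the following.
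\begin{itemize}
\item[$(*)$] No smooth germ $\Theta$ at $0\in\cJ$ with non-zero $\kappa$-jet vanishes at $j(x)$ for all $x\in W^s_\Sigma(p)$ close to $p$.
\end{itemize}

\subsection{Openness}

\begin{lemma}\label{lemma_open}
If a system satisfies $(*)$, then all nearby systems in $\cA$ are $k$-free at the continuation of $p$.
\end{lemma}

\begin{proof}
Assume that a sequence of systems which are not $k$-free converges to the given one. We first work with one member of the sequence. The constants $C$, $C_l$, $C_l'$, $\delta$ and $\delta'$ below do not depend on which one.

There is a smooth function with non-zero differential which vanishes on the image under $j$ of an open subset of $W^s_\Sigma(p)$. This subset contains a point $x$ homoclinic to the orbit of $p$. The backward orbit of $x$ meets $W^u_\Sigma(p)$ at a point $y_0$ close to $p$. We transport the function along the orbit from $x$ to $y_0$. This gives a germ $\Theta_0$ at $0\in\cJ_{y_0}$, with $d\Theta_0(0)\ne0$, which vanishes at $j(z)$ for all $z\in W^s_\Sigma(y_0)$ close to $y_0$. Put
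$$
y_n=f^{-n}(y_0),\qquad\Theta_{n+1}=\Theta_n\circ\cF_{y_{n+1}}.
$$
Let $B_\delta\subset\cJ$ be a small closed ball about $0$. Choose $\delta'>0$ so that $j(z)\in B_\delta$ whenever $z\in W^s_\Sigma(y)$ and $\dist(z,y)\le\delta'$. By~\eqref{eq_kappa}, there is $n_0$ such that for $n\ge n_0$ the function $\Theta_n$ is defined on $B_\delta$ and vanishes at $j(z)$ for all $z\in W^s_\Sigma(y_n)$ with $\dist(z,y_n)\le\delta'$.

Let $m_n$ be the norm of the $\kappa$-jet of $\Theta_n$ at $0$, and let $M_n^l=\sup_{B_\delta}\|D^l\Theta_n\|$. The chain rule and Taylor's formula give
$$
M^l_{n+1}\le\lambda^lM_n^l+C_l\sum_{1\le i<l}M_n^i,\qquad
M_n^i\le C(m_n+\delta M_n^{\kappa+1})\quad\text{for }i\le\kappa,
$$
with constants independent of $\delta$. In particular,
$$
M_{n+1}^{\kappa+1}\le(\lambda^{\kappa+1}+C\delta)M_n^{\kappa+1}+Cm_n.
$$
Put $\nu=\lambda^{\kappa+1/2}$ and fix $\delta$ so small that $\lambda^{\kappa+1}+C\delta<\nu$. Let
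$$
m_n^*=\max_{n_0\le i\le n}\nu^{n-i}m_i.
$$
Then $m_n^*\ge m_n$ and $m^*_{n+1}\ge\nu m_n^*$. Divide the above inequalities by $m^*_{n+1}$. First for $l=\kappa+1$, then for $l\le\kappa$, and then by induction for all larger $l$, we obtain
$$
\limsup_{n\to\infty}M_n^l/m_n^*\le C_l'.
$$
On the other hand,~\eqref{eq_kappa} gives $\|d\Theta_n(0)\|\ge\lambda^{\kappa n}\|d\Theta_0(0)\|$. So $\nu^{-n}m_n\to\infty$, and therefore $m_n^*=m_n$ for infinitely many $n$.

For the $i$-th system of the sequence choose such an $n$, so large that $y_n$ is within $1/i$ of the periodic point and $M_n^l\le(C_l'+1)m_n$ for all $l\le i$. A subsequence of the resulting functions $\Theta_n/m_n$ converges in $C^\infty(B_\delta)$ as $i\to\infty$. The limit has a $\kappa$-jet of norm $1$. By continuity it vanishes at the jets $j(x)$ of the limit system for all $x$ close to $p$. This contradicts $(*)$.
\end{proof}

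\subsection{Density}
We first reduce $(*)$ to a finite dimensional condition. Let $B\subset\cJ$ be a small open ball about $0$ on which $\cF=\cF_p$ has normal coordinates.

\begin{lemma}\label{lemma_finite}
There is a number $D$, depending only on $\cF$, $\lambda$ and $\kappa$, with the following property. If $(*)$ fails, then a non-zero polynomial of degree at most $D$ in the normal coordinates vanishes at every $j(x)\in B$.
\end{lemma}

\begin{proof}
Let $\Theta$ violate $(*)$. Composition with $\cF$ acts invertibly on $\kappa$-jets. So the $\kappa$-jet of $\Theta\circ\cF^n$ has norm at least $c\,c_0^n$, where $c_0>0$ depends only on $\cF$ and $\kappa$. Fix $l\ge\kappa$ with $\lambda^l<c_0$, and let $\Theta_l$ be the Taylor polynomial of $\Theta$ of degree $l$ in the normal coordinates.

The polynomials $\Theta_l\circ\cF^n$ have degree bounded by some $D$ and norm at least $c'c_0^n$. At a point $j(x)\in B$ they are $O(\lambda^{ln})$, because $\Theta(\cF^nj(x))=0$ for large $n$. Normalize them and take a limit.
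\end{proof}

Let $\cN$ be the closure of the forward orbit of $W^s_\Sigma(p)$. A perturbation supported away from $\cN$ does not change $\cF$, nor the eigenvalues at $p$.

\begin{lemma}\label{lemma_move}
Let $x_1,\dots,x_m\in W^s_\Sigma(p)$ be homoclinic points on distinct orbits. Given a neighborhood of the system in $\cA$, there are neighborhoods $O_i$ of $j(x_i)$ in $\cJ$ with the following property. For any $s_i\in O_i$ there is a perturbation in the given neighborhood, supported away from $\cN$, for which all $s_i$ belong to the image of $j$.
\end{lemma}

\begin{proof}
Choose a point $w_i\notin\cN$ on the backward orbit of $x_i$. Homoclinic orbits accumulate only on the orbit of $p$. So the $w_i$ have disjoint neighborhoods, away from $\cN$, each of which meets the closure of the union of the $m$ orbits in a single orbit segment (a single point in the case of diffeomorphisms).

We perturb in these neighborhoods. Before its passage near $w_i$, the germ of the unstable leaf along the $i$-th orbit is unaffected, and so is the function $a$ on it. The perturbation modifies this pair once. Afterwards the unperturbed dynamics carries its jet to $\cJ$ by a local diffeomorphism. The $m$ modifications are independent, and the jets depend smoothly on the parameters of a perturbation. By the implicit function theorem it is enough to show that, to first order, a perturbation near $w=w_i$ can move the jet in any direction.

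{\it Flows.} For the weight $1$, the disc together with its function is just the strong unstable leaf, up to a time shift. Take coordinates $(\xi,\eta,t)$ near $w$ in which $X=\partial_t$, the leaf $W^u_{loc}(w)$ is $\{\xi=0,\ t=0\}$, and the invariant volume, if there is one, is standard. Let $\beta(t)$ be a bump function with integral $1$. For polynomials $g$ and $Q$ consider the divergence free field
$$
Y=\beta(t)\big(g(\eta)\partial_\xi+Q(\eta)\partial_t\big)-\beta'(t)Q(\eta)\,\xi_1\partial_{\xi_1}.
$$
The closed form $\iota_Y\mathrm{vol}$ has a primitive which vanishes for $t$ outside the support of $\beta$, given by the radial homotopy in $(\xi,\eta)$. Cutting off this primitive in $(\xi,\eta)$ makes $Y$ compactly supported. It remains divergence free and is unchanged near the $t$-axis. For $X+\eps Y$, the strong unstable leaf leaves the box displaced by $\eps(g(\eta),Q(\eta))+O(\eps^2)$ in the coordinates $(\xi,t)$. This gives all directions.

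{\it Diffeomorphisms.} Take coordinates near $w$ in which $W^u_{loc}(w)=\{\xi=0\}$ and the invariant volume or symplectic form, if there is one, is standard. We precompose $F$ with the time $\eps$ map of a vector field, cut off by means of its primitive or its Hamiltonian when necessary. The fields $g(\eta)\partial_\xi$, with $g$ a gradient in the symplectic case, move the jet of the disc in all directions. It remains to move $a$ while keeping the disc.

For the weight $\log|\det DF|$ we use $Q(\eta)\xi_1\partial_{\xi_1}$. It fixes the disc pointwise and changes $a$ by $\eps Q$, up to a constant.

For the weight $\log J^uF$, consider $e^{-a}$ times the Riemannian volume of the disc. By~\eqref{eq_ab}, this measure is simply pushed forward by the dynamics, up to a constant factor. Any vector field $\chi(\eta)\partial_\eta$ on the disc extends to the divergence free field $\chi\partial_\eta-(\operatorname{div}\chi)\xi_1\partial_{\xi_1}$. In the symplectic case it extends to the field with Hamiltonian $\pm\langle\xi,\chi(\eta)\rangle$. To first order, the extension changes $a$ by $\eps$ times the divergence of $\chi$ with respect to the above measure, up to a constant. This divergence can be any smooth function.
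\end{proof}

We can now finish the proof of Proposition~\ref{prop_generic}. Let $m$ be the dimension of the space of polynomials of degree at most $D$ on $\cJ$. Take homoclinic points $x_1,\dots,x_m$ on distinct orbits with $j(x_i)\in B$, and let $O_i\subset B$ be given by Lemma~\ref{lemma_move}. A non-zero polynomial cannot vanish on $O_i$. So we can choose the points $s_i\in O_i$, one after another, in such a way that no non-zero polynomial of degree at most $D$ in the normal coordinates vanishes at all of them.

By Lemma~\ref{lemma_finite}, the corresponding perturbation satisfies $(*)$. By Lemma~\ref{lemma_open}, the weight is free for all systems near this perturbation. Thus the interior of the set of systems with free weight is dense in $\cA$. \qed

\section{Proof of Theorem~\ref{thm_weights}}

Fix the flow or diffeomorphism, a periodic point $p$ and an admissible $k$. By Proposition~\ref{prop_criterion} and time reversal, it is enough to prove that the functions $\phi\in C^\infty(M)$ which are not $k$-free at $p$ form a meager set.

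Write $j_\phi(x)$ for the jet defined by $\phi$. Its component $g$ does not depend on $\phi$, and its component $a$ is linear and continuous in $\phi$. Choose $\lambda<1<L$ such that the moduli of the eigenvalues of $\cF$ lie in $(1/L,\lambda)$, and an integer $l$ with $\lambda^lL<1$. These choices do not depend on $\phi$.

Let $\omega$ be one of the coefficients of $a$, viewed as a coordinate on $\cJ^k$, and let $\varpi$ be the collection of all other coordinates. Let $U$ be a non-empty set from a countable base of $W^s_\Sigma(p)$, and let $N$ be an integer. Denote by $\cB=\cB(\omega,U,N)$ the set of all $\phi$ such that
$$
\omega\circ j_\phi=G\circ\varpi\circ j_\phi\quad\text{on }U
$$
for some function $G$ with $\|G\|_{C^{l-1,1}}\le N$. This set is closed by the Arzel\`a--Ascoli theorem. By the implicit function theorem, every $\phi$ which is not $k$-free belongs to one of these countably many sets. We assume that $\cB$ has an interior point $\phi_0$ and derive a contradiction.

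We use the notation of Section~\ref{sec_nearby} for the weight $\phi_0$, with a norm in which $\|D\cF_y\|\le\lambda$ and $\|(D\cF_y)^{-1}\|\le L$ near $0$. Let $m$ exceed the dimension of the space of polynomials in $\varpi$ of degree less than $l$. Take a homoclinic point $x\in U$, and a point $y_0\in W^u_\Sigma(p)$ on its backward orbit, close to $p$. Take homoclinic points $x_1,\dots,x_m\in W^s_\Sigma(p)$ close to $p$, such that the orbits of $x,x_1,\dots,x_m$ are distinct. Put
$$
z_{i,n}=W^u_\Sigma(x_i)\cap W^s_\Sigma(f^{-n}y_0),
$$
so that $z_{i,n}\to x_i$. Let $x_{i,n}\in W^s_\Sigma(p)$ be the image of $f^n(z_{i,n})$ under the holonomy along the orbit from $y_0$ to $x$. Since the maps $\cF_y$ contract,
\begin{equation}\label{eq_cluster}
j_{\phi_0}(x_{i,n})=j_{\phi_0}(x)+O(\lambda^n).
\end{equation}
In particular $x_{i,n}\in U$ for large $n$.

Choose points $w_i$ on the backward orbits of the $x_i$ as in Lemma~\ref{lemma_move}. A function $\psi$ supported near $w_i$ can produce any prescribed $k$-jet of $a$ at $x_i$, and it contributes nothing at the other $m-1$ points. So there is a finite dimensional space $\Psi$ of functions, supported away from $\cN$ and from the orbit of $x$, such that the map $\Psi\to(\cV^k)^m$ given by these jets is onto. By continuity, the corresponding maps for the points $z_{i,n}$ have uniformly bounded right inverses for large $n$.

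For large $n$ the orbit segment from $z_{i,n}$ to $x_{i,n}$ lies close to the union of $\cN$ and the orbit of $x$, so it misses the supports. Hence the contribution of $\psi$ to the jet at $x_{i,n}$ is obtained from its contribution at $z_{i,n}$ by composition with the holonomy. This is a linear isomorphism of $\cV^k$ whose inverse has norm $O(L^n)$.

It follows that there is $\eps>0$ with the following property. For all large $n$ and all $v\in\R^m$ with $|v|\le\eps L^{-n}$, there is $\psi\in\Psi$ with $\phi_0+\psi\in\cB$ which changes the coordinate $\omega$ of the jet at $x_{i,n}$ by $v_i$ and changes no other coordinate. Let $G$ and $\tilde G$ be the functions associated with $\phi_0$ and $\phi_0+\psi$. Then
$$
v_i=(\tilde G-G)\big(\varpi(j_{\phi_0}(x_{i,n}))\big).
$$
By~\eqref{eq_cluster} and Taylor's formula, $v$ lies within $C\lambda^{ln}$ of the subspace of $\R^m$ formed by the values of polynomials of degree less than $l$ at these $m$ points. This subspace is proper and does not depend on $v$. Taking $v$ orthogonal to it and of length $\eps L^{-n}$, we get $\eps L^{-n}\le C\lambda^{ln}$. This is false for large $n$. \qed

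\section{Proof of Corollary~\ref{cor_KL}}

Let $\phi_1$ belong to the residual set given by Theorem~\ref{thm_weights} for the geodesic flow $X_1^t$ of $g_1$. The two geodesic flows admit an orbit equivalence which preserves the free homotopy classes of closed geodesics, and $\phi_1,\phi_2$ match under it. So we may take this orbit equivalence $H$ to be a smooth diffeomorphism. Let $\alpha_1,\alpha_2$ be the Liouville forms and put $\beta=H^*\alpha_2$. Then $d\beta$ has $X_1$ in its kernel, and is therefore invariant under $X_1^t$.

We claim that $d\beta=c\,d\alpha_1$ for a constant $c$. For this we may assume that $S$ is oriented. Let $n=\dim S$. By invariance, $d\beta$ vanishes on $E^s\times E^s$ and on $E^u\times E^u$. Since the curvature is constant, its restriction to $E^s\times E^u$ is given by a matrix valued function on the oriented frame bundle which is invariant under the frame flow. This flow is ergodic, so the matrix is constant. By equivariance it commutes with $SO(n-1)$.

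If $n\ge4$, the matrix is scalar, which is the claim. If $n=3$, it may also contain a multiple of the rotation by a right angle. The corresponding 2-form restricts to a non-zero multiple of the area form on the unit tangent spheres. The exact forms $d\beta$ and $d\alpha_1$ have zero integral over these spheres, so that multiple is zero.

Thus $\beta-c\alpha_1$ is closed. As $n\ge3$, its cohomology class is the pull-back of a class $\vartheta\in H^1(S,\R)$. Integrating over closed geodesics, we find that their lengths satisfy
$$
\operatorname{length}_{g_2}(\gamma)=c\operatorname{length}_{g_1}(\gamma)+\vartheta(\gamma)
$$
for every non-trivial free homotopy class $\gamma$. Replacing $\gamma$ by its inverse shows that $\vartheta(\gamma)=0$, and hence $c>0$. So $g_2$ and $c^2g_1$ have the same marked length spectrum. By Hamenst\"adt's theorem~\cite{Ham99}, a closed negatively curved manifold with the marked length spectrum of a negatively curved locally symmetric one is isometric to it. \qed

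\end{document}
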